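\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\cC{{\mathcal C}}
\def\cP{{\mathcal P}}
\def\cL{{\mathcal L}}
\def\cJ{{\mathcal J}}
\def\fM{{\mathfrak M}}
\def\fS{{\mathfrak S}}
\def\one{{\bf 1}}
\def\eps{{\varepsilon}}
\def\En{\operatorname{En}}

\begin{document}

\title[Long progressions of primes]{Almost every prime up to $N$ begins a progression of $c\log\log N$ primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N13, 11B25, 11B30}

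\begin{abstract}
We prove that, for large $N$, the primes up to $N$ contain arithmetic progressions of every length $k\leq\frac1{250}\log\log N$. Throughout this range the number of progressions is the one predicted by Hardy and Littlewood, almost every prime occurs as a first term, and almost every admissible integer occurs as a common difference.

These results follow from the Gowers uniformity of the primes up to order $\frac1{250}\log\log N$, a range which is best possible apart from the constant. Three ideas go into the proof. Invariance under many prime dilations forces a frequency to be nearly rational. Rational frequencies with many additive relations can be put over a common denominator. Together these facts allow one to lower the degree in a Type II sum at the cost of an absolute power at each step. Neither Szemer\'edi's theorem nor an inverse theorem for the Gowers norms is needed.
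\end{abstract}

\maketitle

\section{Introduction}

Green and Tao \cite{gt} proved that the primes contain arithmetic progressions of every length $k$. It is natural to ask how soon such a progression appears. The usual heuristics (see Granville \cite{granville}) place the first one at $k^{(1/2+o(1))k}$, so that the longest progression of primes up to $N$ should have length about $2\log N/\log\log N$. The bound which Green and Tao extracted from their argument \cite{gt-bound} is a tower of exponentials in $k$ of height seven.

For fixed $k$ a great deal more is now known. The Hardy--Littlewood asymptotic for the number of progressions was established by Green, Tao and Ziegler \cite{gt-linear,gt-mobius,gtz}. Tao and Ter\"av\"ainen \cite{tt} made the error term quantitative, and Leng \cite{leng} improved it substantially using the inverse theorem of Leng, Sah and Sawhney \cite{lss}. Ter\"av\"ainen \cite{ter} has extended the underlying uniformity estimates to short intervals. In the direction of sparse subsets of the primes there is the work of Ter\"av\"ainen and Wang \cite{tw}, and the quasipolynomial bound in Szemer\'edi's theorem recently obtained by OpenAI \cite{oai-ap} recovers the Green--Tao theorem from the density of the primes alone. For progressions with small common difference, see Shao \cite{shao}. All of these results involve constants whose dependence on $k$ is left unspecified.

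In this paper $k$ is allowed to grow with $N$.

\begin{theorem}\label{main}
If $N$ is sufficiently large and $k\leq\frac1{250}\log\log N$, then the primes up to $N$ contain an arithmetic progression of length $k$. In particular, for large $k$ there is a $k$-term progression of primes whose terms are at most $\lceil\exp(\exp(250k))\rceil$.
\end{theorem}

We can also count these progressions, and prescribe either the first term or the common difference almost at will. Put $\fS_k:=\prod_p\beta_p$, where
\[
\beta_p:=\frac1p\Big(\frac p{p-1}\Big)^{k-1}\quad(p\leq k),\qquad
\beta_p:=\Big(1-\frac{k-1}p\Big)\Big(\frac p{p-1}\Big)^{k-1}\quad(p>k).
\]
Call a positive integer \emph{admissible} if it is divisible by every prime $p\leq k$.

\begin{theorem}\label{count}
Let $N$ be sufficiently large and let $3\leq k\leq\frac1{250}\log\log N$. Then the following hold, with absolute implied constants.
\begin{enumerate}
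\item[(i)] If $\Lambda$ is the von Mangoldt function, then
\[
\sum_{\substack{n,d\geq1\\ n+(k-1)d\leq N}}\prod_{i=0}^{k-1}\Lambda(n+id)
=\big(1+O(e^{-(\log N)^{1/5}})\big)\frac{\fS_kN^2}{2(k-1)}.
\]
\item[(ii)] With $O(Ne^{-(\log N)^{1/5}})$ exceptions, every prime $p\leq N/2$ is the first term of an increasing $k$-term progression of primes up to $N$.
\item[(iii)] With $O(Ne^{-(\log N)^{1/5}})$ exceptions, every admissible $d\leq N/2k$ is the common difference of a $k$-term progression of primes up to $N$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is immediate from part (ii). It still falls short of the conjectured truth by essentially one exponential. We shall see in \S\ref{remarks} that $\log\log N$ is the order of magnitude at which the primes cease to be Gowers uniform.

Apart from classical facts, the one result we assume is the recent theorem that there are no Landau--Siegel zeros \cite{oai-siegel,banks,guo}. It is stated as Theorem \ref{siegel} below.

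\section{An outline of the proof}\label{outline}

Let $N$ be a large integer, and define
\[
z:=\exp((\log N)^{1/3}),\qquad W:=\prod_{p\leq z}p,\qquad
\Lambda^\sharp(n):=\frac W{\varphi(W)}\one_{(n,W)=1}.
\]
Fix a prime $N'\in(2N,4N]$. We regard a function on $\{1,\dots,N\}$ as a function on $\Z_{N'}:=\Z/N'\Z$ by extending it by zero. Most of the paper is devoted to the following estimate, from which Theorem \ref{count} is deduced in \S\ref{counting}.

\begin{theorem}[Gowers uniformity of growing order]\label{gowers}
If $N$ is sufficiently large and $2\leq s\leq\frac1{250}\log\log N$, then
\[
\|(\Lambda-\Lambda^\sharp)\one_{[1,N]}\|_{U^s(\Z_{N'})}\leq\exp(-(\log N)^{1/4}).
\]
\end{theorem}

If this fails, then $\Lambda-\Lambda^\sharp$ correlates with a multiple correlation sequence $\phi$ (\S\ref{correlation}). Vaughan's identity leads to a sequence $g(b)$ which has very small exponential sums on the major arcs, and which nevertheless correlates with $\phi(pb)$ for many primes $p$ of a certain size (\S\ref{primes}). We have to show that there is no such $g$, and in doing so we may only lose exponents of size $e^{O(s)}$.

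We first difference $s-1$ times, after which $\phi$ has become constant. We then undo the differences one at a time. At each level we find that many derivatives $\Delta_hg$ have substantial Fourier mass near some frequency $\xi(h)$. In \S\ref{dilation} we use the freedom to vary $p$ to show that $\xi(h)$ is close to a rational number. In \S\ref{thick} we show that many of these rationals share a denominator. This puts us in a position to undo the next difference.

Two quantities are tracked along the way: the strength $\lambda$ of the correlations and the size $R$ of the denominators. The arguments of \S\ref{dilation} and \S\ref{thick} do involve exponents of size $e^{O(s)}$, and compounding these over $s$ levels would be too expensive. They are therefore arranged to affect only $\log R$, and to do so additively. The strength merely drops from $\lambda$ to $\lambda^{85}$ at each level.

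Several of the devices used have a history. Degree lowering, and the interchange of differencing with the formation of dual functions, are due to Peluse \cite{peluse} and Peluse and Prendiville \cite{pp}; Grimmelt and Ter\"av\"ainen \cite{grimmelt} have applied them to linear patterns with random coefficients. Replacing a function by a dual function, as in \S\ref{correlation}, is what Manners \cite{manners} calls stashing. Proposition \ref{rational} was suggested by the fact that strongly stationary systems have no irrational eigenvalues, for which see Jenvey \cite{jenvey} and Frantzikinakis and Host \cite{fh}. The additive quadruples in \S\ref{lowering} are found as in Gowers \cite{gowers}. Splitting an additive energy one prime at a time, as in \S\ref{thick}, is in the spirit of Chang \cite{chang} and of P\'alv\"olgyi and Zhelezov \cite{pz}.

\section{Notation}\label{notation}

All implied constants are absolute. We write $[X]:=\{1,\dots,\lfloor X\rfloor\}$, $e(\theta):=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\Z$. The symbol $\E$ denotes an average, $\tau$ is the divisor function, and $\cJ$ is complex conjugation. A function is \emph{$1$-bounded} if its modulus is at most $1$. We put
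\[
\Delta_tf(x):=f(x+t)\overline{f(x)},\qquad \Delta_h:=\Delta_{h_1}\cdots\Delta_{h_j}\quad\text{for }h=(h_1,\dots,h_j).
\]
The Gowers norm on $\Z_{N'}$ is given by $\|f\|_{U^s}^{2^s}=\E_{x\in\Z_{N'}}\E_{h\in\Z_{N'}^s}\Delta_hf(x)$. We recall the generalised von Neumann inequality (cf. \cite[Theorem 3.2]{gowers}): if $\psi_0,\dots,\psi_s$ are pairwise linearly independent linear forms on $\Z_{N'}^2$ and $f_0,\dots,f_s$ are $1$-bounded, then
\begin{equation}\label{gvn}
\Big|\E_{x\in\Z_{N'}^2}\prod_{i=0}^sf_i(\psi_i(x))\Big|\leq\min_i\|f_i\|_{U^s}.
\end{equation}
The size of a finitely supported $F:\Z\to\C$ on the major arcs is measured by
\[
\|F\|_{\fM(Q)}:=\max\Big|\sum_{n\in I}F(n)e(cn/r)\Big|,
\]
the maximum being over all intervals $I$ and all integers $c$ and $1\leq r\leq Q$.

In \S\S\ref{correlation}--\ref{lowering}, $s\geq2$ and $P$ are integers, and we assume that
\begin{equation}\label{params}
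\log P\geq K^2,\qquad\text{where }K:=10^{4s}.
\end{equation}
We set
\[
Y:=P^{2^{s+1}},\qquad\delta:=P^{-8^{-s}},\qquad\eta:=P^{-1/K},
\]
so that $\delta\leq\eta\leq e^{-K}$ and $\delta\leq1/(48\log P)$. Finally $\cP$ is the set of primes in $(P,2P]$, and $\E_p$ always means $\E_{p\in\cP}$. By Chebyshev's estimates $|\cP|\geq P/(3\log P)$.

\section{Correlation sequences}\label{correlation}

\begin{definition}
Let $j,m\geq1$. We write $\cC_j(\Z^m)$ for the convex hull of all functions
\[
\psi(x)=\E_{y\in G}\prod_{i=1}^jf_i(y+L_ix),
\]
where $G$ is a finite abelian group, the $L_i:\Z^m\to G$ are homomorphisms, and the $f_i:G\to\C$ are $1$-bounded.
\end{definition}

These classes are preserved by conjugation, by multiplication by scalars of modulus at most $1$, and by integer affine substitutions. They are also closed under products, as one sees by taking the product of the groups. It is important that $j$ does not increase in the process. The class $\cC_1$ consists of constants.

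For finitely supported $F:\Z^m\to\C$ put $\|F\|_{[j]}:=\sup_{\psi\in\cC_j(\Z^m)}|\sum_xF(x)\psi(x)|$.

\begin{lemma}[van der Corput]\label{vdc}
For $j\geq2$ we have $\|F\|_{[j]}^2\leq\sum_{t\in\Z^m}\|\Delta_tF\|_{[j-1]}$.
\end{lemma}

\begin{proof}
It suffices to test $F$ against a function $\psi$ of the displayed form. Replacing $y$ by $y-L_1x$, we may assume that $L_1=0$. By Cauchy--Schwarz in $y$,
\[
\Big|\sum_xF(x)\psi(x)\Big|^2\leq\sum_t\sum_x\Delta_tF(x)\,\E_y\prod_{i=2}^j(\Delta_{L_it}f_i)(y+L_ix).\qedhere
\]
\end{proof}

We shall need correlation sequences whose constituents are themselves correlation sequences.

\begin{definition}
A function $\phi:\Z\to\C$ is \emph{tame} if
\begin{equation}\label{tame}
\phi(x)=\E_{y\in\Z_q}\prod_{i=1}^sf_i(y+v_ix)
\end{equation}
for some $q\geq1$, some integers $v_i$, and some $f_i\in\cC_s(\Z)$ of period $q$.
\end{definition}

If $\phi$ is tame then $\phi\in\cC_s(\Z)$, and both $\overline\phi$ and $x\mapsto\phi(ax)$, for $a\in\Z$, are tame.

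\begin{proposition}[Non-uniformity implies a tame correlation]\label{stash}
Let $N'>s$ be prime and let $F:\Z_{N'}\to[-1,1]$. Then there is a tame $\phi$ of period $N'$ with $|\E_{x\in\Z_{N'}}F(x)\phi(x)|\geq\|F\|_{U^s}^{4^s}$.
\end{proposition}

\begin{proof}
Write $T(f_0,\dots,f_s):=\E_{x,d}\prod_{i=0}^sf_i(x+id)$. In the definition of the Gowers norm, replace $h$ by $h+(d,\dots,d)$ and average over $d$. We find that for some $h$ the functions
\[
f_i(y):=\prod_{\omega\in\{0,1\}^s,\ |\omega|=i}F(y+\omega\cdot h)
\]
satisfy $T(f_0,\dots,f_s)\geq\|F\|_{U^s}^{2^s}$. Note that $f_0=F$.

For any $i$ we have $T=\E f_iD_i$, where $D_i(y):=\E_d\prod_{l\neq i}f_l(y+(l-i)d)$. Replacing $f_i$ by $D_i$ turns $T$ into $\E D_i^2\geq T^2$. Moreover $D_i\in\cC_s(\Z)$, because each $l-i$ is invertible modulo $N'$. Make this replacement for $i=1,\dots,s$ in turn. We arrive at $f_1,\dots,f_s\in\cC_s(\Z)$ with $T(F,f_1,\dots,f_s)\geq\|F\|_{U^s}^{4^s}$. If $v_i$ is an inverse of $i$ modulo $N'$, then $\phi(x):=\E_d\prod_{i=1}^sf_i(i(d+v_ix))$ is as required.
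\end{proof}

\section{Dilation by a random prime}\label{dilation}

In this section we study a correlation sequence $\Theta(p,x)$ on the sparse set where $p\mid x$. The two propositions below both come from the next lemma, which removes $\Theta$ altogether.

\begin{lemma}\label{cube}
Let $X\geq Y$ be an integer and let $\Theta\in\cC_s(\Z^2)$. For each $p\in\cP$ let $F_p$ be supported on $[X]$, with $|F_p(x)|\leq1+p\one_{p\mid x}$. Suppose that
\[
\E_p\Big|\sum_xF_p(x)\Theta(p,x)\Big|\geq\delta X/2.
\]
Then there are \emph{distinct} primes $p_\omega\in\cP$ and integers $y_\omega$, indexed by $\omega\in\{0,1\}^{s-1}$, such that
\begin{equation}\label{cube-large}
\Big|\sum_x\prod_\omega\cJ^{|\omega|}F_{p_\omega}(x+y_\omega)\Big|\geq X/P.
\end{equation}
\end{lemma}

\begin{proof}
Put $F(p,x):=c_pF_p(x)$ for $p\in\cP$, where $|c_p|=1$ and $c_p$ is chosen so that $\sum_xF(p,x)\Theta(p,x)\geq0$. Put $F(a,x):=0$ for $a\notin\cP$. Let $t_i=(u_i,y_i)$ range over the integer points with $|u_i|<P$ and $|y_i|<X$. Call $t=(t_1,\dots,t_j)$ \emph{generic} if the $2^j$ sums $\omega\cdot u$, $\omega\in\{0,1\}^j$, are distinct. For $0\leq j\leq s-1$ define
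\[
A_j:=\frac1{PX}\E_{t_1,\dots,t_j}\one_{t\text{ generic}}\|\Delta_tF\|_{[s-j]}.
\]
By hypothesis $A_0\geq\delta/(6\log P)\geq8\delta^2$. We claim that
\begin{equation}\label{Aj}
A_j^2\leq4A_{j+1}+P^{-1/2}\qquad(0\leq j\leq s-2).
\end{equation}
By Cauchy--Schwarz and Lemma \ref{vdc},
\[
A_j^2\leq\frac4{PX}\E_{t_1,\dots,t_{j+1}}\one_{(t_1,\dots,t_j)\text{ generic}}\|\Delta_{t_1}\cdots\Delta_{t_{j+1}}F\|_{[s-j-1]}.
\]
It remains to bound the contribution of those $t=(t_1,\dots,t_{j+1})$ which are not generic although $(t_1,\dots,t_j)$ is. Given $u_1,\dots,u_j$, this confines $u_{j+1}$ to at most $3^j$ values.

Fix such a $u$, and fix $a$ for which all the $p_\omega:=a+\omega\cdot u$, $\omega\in\{0,1\}^{j+1}$, lie in $\cP$. Then
\[
|\Delta_tF(a,x)|\leq\prod_\omega(1+p_\omega\one_{p_\omega\mid x+\omega\cdot y}).
\]
No prime occurs more than twice among the $p_\omega$, and any two of the forms $x+\omega\cdot y$ are linearly independent modulo every prime. Hence the right-hand side, as a periodic function of $(x,y_1,\dots,y_{j+1})$, has mean $2^{2^{j+1}}$. Its period is at most $Y\leq X$, so its average over our ranges is at most $2^{j+2}$ times this. The contribution in question is thus at most $4\cdot3^j2^{j+2}2^{2^{j+1}}/P\leq P^{-1/2}$, and \eqref{Aj} follows.

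Since $\delta^{2^s}\geq P^{-1/4}$, induction gives $A_j\geq8\delta^{2^{j+1}}$ for $j\leq s-1$. In particular $A_{s-1}\geq1/P$. As $\|\cdot\|_{[1]}$ is the modulus of the sum, there are a generic $t$ and an $a\in(P,2P]$ with $|\sum_x\Delta_tF(a,x)|\geq X/P$. This is \eqref{cube-large}.
\end{proof}

In the next two proofs we write $D:=\prod_\omega p_\omega$, so that $D\leq(2P)^{2^{s-1}}\leq Y^{1/2}$.

\begin{proposition}[Multiples of a random prime are typical]\label{sample}
Let $\psi\in\cC_s(\Z)$, let $X\geq Y^2$ be an integer, and let $I\subseteq[X]$ be an interval. Then
\[
\E_p\Big|\sum_{x\in I}(p\one_{p\mid x}-1)\psi(x)\Big|\leq\delta X.
\]
\end{proposition}

\begin{proof}
If not, apply Lemma \ref{cube} with $F_p(x):=(p\one_{p\mid x}-1)\one_I(x)$ and $\Theta(a,x):=\psi(x)$. The summand in \eqref{cube-large} is the restriction to an interval of a function which has period $D$ and is bounded by $D$. This function has mean zero, because the $p_\omega$ are distinct. Thus $X/P\leq D^2\leq Y$, a contradiction.
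\end{proof}

\begin{proposition}[Frequencies are nearly rational]\label{rational}
Let $\Theta\in\cC_s(\Z^2)$, let $\theta\in\R$ and let $\ell\geq1$ be an integer. If
\[
\E_p\big|\E_{m\in[\ell]}e(\theta m)\Theta(p,pm)\big|\geq\delta,
\]
then $\|\rho\theta\|\leq Y/\ell$ for some integer $1\leq\rho\leq Y$.
\end{proposition}

\begin{proof}
We may suppose that $\ell>Y$. Apply Lemma \ref{cube} with $X:=2P\ell$ and
\[
F_p(x):=p\one_{p\mid x}e(\theta x/p)\one_{[p\ell]}(x).
\]
The non-zero terms in \eqref{cube-large} are indexed by a progression of step $D$. They have modulus $D$, and they form a geometric series with ratio $e(\rho\theta)$, where
\[
\rho:=\sum_\omega(-1)^{|\omega|}D/p_\omega.
\]
Exactly one term of this sum is coprime to any given $p_\omega$, so $\rho\neq0$. Also $|\rho|\leq Y$. Summing the series gives $X/P\leq D/(2\|\rho\theta\|)$, and the result follows on replacing $\rho$ by $|\rho|$.
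\end{proof}

\section{Thick sets and common denominators}\label{thick}

By a \emph{line} in $\Z_M^j$ we mean a set obtained by fixing all coordinates but one.

\begin{definition}
A non-empty set $S\subseteq\Z_M^j$ is \emph{$\lambda$-thick} if every line which meets $S$ contains at least $\lambda M$ of its points. The one-point set $\Z_M^0$ is $\lambda$-thick for every $\lambda$.
\end{definition}

Forgetting the last coordinate takes $\lambda$-thick sets to $\lambda$-thick sets. By induction, a $\lambda$-thick subset of $\Z_M^j$ has at least $(\lambda M)^j$ points.

\begin{lemma}\label{prune}
If a non-empty set $S\subseteq\Z_M^j$ meets at most $|S|/(\lambda M)$ lines, then it has a $\lambda$-thick subset.
\end{lemma}

\begin{proof}
While some line contains at least one but fewer than $\lambda M$ of the remaining points, delete those points. No line is used twice, so fewer than $|S|$ points are deleted.
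\end{proof}

Given $\alpha:S\to\Q/\Z$ and $T\subseteq S$, let $\En(T)$ be the number of quadruples $(h_1,\dots,h_4)\in T^4$ for which
\[
h_1+h_2=h_3+h_4\quad\text{and}\quad\alpha(h_1)+\alpha(h_2)=\alpha(h_3)+\alpha(h_4).
\]

\begin{proposition}[Common denominator]\label{common}
Let $j\geq1$ and $0<\lambda\leq1/2j$. Let $S\subseteq\Z_M^j$ be $\lambda$-thick, and let every value of $\alpha:S\to\Q/\Z$ have order at most $Y$. Suppose that
\begin{equation}\label{energy}
\En(T)\geq\lambda^{12}|T|^4/M\quad\text{whenever $T\subseteq S$ lies on a line.}
\end{equation}
Then there are a $\lambda^{85}$-thick set $S'\subseteq S$ and an integer $1\leq U\leq Y^{32^j}$ such that $U\alpha(h)=0$ for all $h\in S'$.
\end{proposition}

\noindent\textit{Remark.} What matters is that the exponent $85$ does not depend on $j$.

\begin{proof}
We construct a partition of $S$ into cells, starting with the single cell $S$. Suppose that for some cell $V$ and some prime power $q$ the set
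\[
V_1:=\{h\in V:q\text{ divides the order of }\alpha(h)\}
\]
satisfies $0<|V_1|\leq32^{-j}|V|$. We then split $V$ into its \emph{small part} $V_1$ and the remainder $V_0$. We continue until no further splitting is possible. For a final cell $V$, let $n(V)$ be the number of times a small part was taken on the way to $V$. Thus
\begin{equation}\label{cell-size}
|V|\leq32^{-jn(V)}M^j.
\end{equation}
In a final cell, a prime power which divides the order of one $\alpha(h)$ divides more than a proportion $32^{-j}$ of these orders. Their least common multiple $U$ therefore satisfies
\[
\log U=\sum_{q\mid U}\Lambda(q)\leq32^j\,\E_{h\in V}\log\operatorname{ord}\alpha(h)\leq32^j\log Y.
\]
It is thus enough to find a $\lambda^{85}$-thick subset of some final cell.

Consider a single splitting. Let $T\subseteq V$, and put $x_i:=\En(T\cap V_i)^{1/4}$. The elements of $\Q/\Z$ whose order is not divisible by $q$ form a subgroup. Hence no quadruple counted by $\En(T)$ has exactly one entry in $V_1$. Now $\En(T)^{1/4}$ is the $L^4$ norm of the Fourier transform of the graph of $\alpha|_T$, so H\"older's inequality bounds the number of quadruples with $h_l\in V_{i_l}$ by $x_{i_1}x_{i_2}x_{i_3}x_{i_4}$. It follows that
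\[
\En(T)\leq x_0^4+6x_0^2x_1^2+4x_0x_1^3+x_1^4\leq(x_0^2+4x_1^2)^2.
\]
Iterate this, and finish with the trivial bound $\En(T\cap V)\leq|T\cap V|^3$. Writing $V(h)$ for the final cell containing $h$, we obtain for every $T\subseteq S$ that
\begin{equation}\label{tree}
\En(T)^{1/2}\leq\sum_{V\text{ final}}4^{n(V)}|T\cap V|^{3/2}=\sum_{h\in T}4^{n(V(h))}|T\cap V(h)|^{1/2}.
\end{equation}

Let $L$ be a line meeting $S$. Say that $h\in S\cap L$ is \emph{bad for $L$} if
\[
|V(h)\cap L|\leq\lambda^{16}16^{-n(V(h))}M.
\]
If $T$ is the set of such $h$, then \eqref{energy} and \eqref{tree} give $\lambda^6|T|^2M^{-1/2}\leq\lambda^8M^{1/2}|T|$. So $|T|\leq\lambda^2M\leq|S\cap L|/2j$. Summing over the lines in all $j$ directions, we see that at most half the points of $S$ are bad for some line.

Choose a final cell $V$ in which the set $V'$ of points that are bad for no line has size at least $|V|/2$, and put $n:=n(V)$. Every line meeting $V'$ contains more than $\lambda^{16}16^{-n}M$ points of $V$. The number of such lines is therefore at most
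\[
\frac{j|V|}{\lambda^{16}16^{-n}M}\leq\frac{|V'|}{\lambda^{17}16^{-n}M}.
\]
By Lemma \ref{prune}, $V'$ has a $\lambda^{17}16^{-n}$-thick subset. Comparing its size with \eqref{cell-size} gives $\lambda^{17}16^{-n}\leq32^{-n}$. Hence $2^{-n}\geq\lambda^{17}$, and so $\lambda^{17}16^{-n}\geq\lambda^{85}$.
\end{proof}

\section{Degree lowering}\label{lowering}

We come now to the central estimate of the paper.

\begin{proposition}[Dilates of a tame sequence]\label{key}
Let $\phi$ be tame and let $B\geq P^K$ be an integer. Let $g$ be supported on $[B]$, with $\sum_b|g(b)|^2\leq B$ and $\|g\|_{\fM(P^K)}\leq P^{-K}B$. Then
\[
\E_p\Big|\sum_bg(b)\phi(pb)\Big|\leq\eta B.
\]
\end{proposition}

The proof takes up this section. We argue by contradiction. After conjugating $\phi$, we may suppose that
\begin{equation}\label{contra}
\E_p\Big|\sum_bg(b)\overline{\phi(pb)}\Big|>\eta B.
\end{equation}
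Put $M:=2B$, and identify $\Z_M$ with the integers in $(-B,B]$. Inner products and $L^2$ norms on $\Z_M$ are averages. We write $\widehat f(\theta):=\E_bf(b)e(-\theta b)$, where frequencies $\theta$ always lie in $\frac1M\Z/\Z$.

\medskip
\noindent\textit{The derived sequences.} With $\phi$ as in \eqref{tame}, define for $0\leq j\leq s-1$ and $h\in\Z^j$
\[
\phi_h(x):=\E_y\prod_{i=j+1}^sf_{i,h}(y+v_ix),\qquad f_{i,h}:=\Delta_{h_1(v_i-v_1)}\cdots\Delta_{h_j(v_i-v_j)}f_i.
\]
When $j=s-1$ this is a constant. For $h\in\Z_M^j$, the function $\Delta_h\one_{[B]}$ is the same whether it is computed in $\Z$ or in $\Z_M$, and it is the indicator of an interval $I_h\subseteq[B]$. Define functions on $\Z_M$ by
\[
\Phi_{h,p}(b):=\one_{I_h}(b)\,\phi_{ph}(pb).
\]

\begin{lemma}\label{derived}
The derived sequences have the following properties.
\begin{enumerate}
\item[(i)] If $j\leq s-2$ then $|\langle f,\Phi_{h,p}\rangle|^2\leq\E_{t\in\Z_M}\langle\Delta_tf,\Phi_{(h,t),p}\rangle$ for all $f:\Z_M\to\C$.
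\item[(ii)] Fix $p$, let $h$ run over a line, and let $t$ be the coordinate which varies. Then $\Phi_{h,p}(b)=\E_yu(b+t,y)\overline{u(b,y)}$ for some $1$-bounded $u:\Z_M\times\Z_q\to\C$ which does not depend on $t$.
\item[(iii)] For each $h$, the function $(a,x)\mapsto\phi_{ah}(x)$ lies in $\cC_s(\Z^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), suppose that $t=h_l$. Let $h'$ consist of the other coordinates of $h$, and let $f_i'$ be $f_{i,ph}$ with the $l$th difference omitted. Replacing $y$ by $y-pbv_l$ shows that we may take
\[
u(b,y):=\one_{I_{h'}}(b)\prod_{i>j}f_i'(y+pb(v_i-v_l)).
\]
For (i), let $u$ be the function just constructed for the line $\{(h,t):t\in\Z_M\}$. The same change of variable gives $\Phi_{h,p}(b)=\E_yf_{j+1,ph}(y)u(b,y)$. Hence $|\langle f,\Phi_{h,p}\rangle|^2\leq\E_y|\langle f,u(\cdot,y)\rangle|^2$, and we expand the square. For (iii), note that $\phi_{ah}(x)$ is an average of products of functions $f_i$ or $\overline{f_i}$, each evaluated at an integer affine form in $(a,x)$. All these factors lie in $\cC_s(\Z^2)$, because $\phi$ is tame.
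\end{proof}

\noindent\textit{The descent.} To each $h$ we attach a seminorm and a spectral weight,
\[
\|f\|_h:=\E_p|\langle f,\Phi_{h,p}\rangle|\leq\|f\|_{L^2},\qquad w_h(\theta):=\E_p|\widehat{\Phi_{h,p}}(\theta)|^2.
\]
Put $\eps_0:=\eta/4$, $\eps_{j+1}:=\eps_j^4/4$ and $\gamma:=\eps_{s-1}$. We shall difference $g$ repeatedly, each time discarding the frequencies at which $w_h$ is too small. The empty tuple is denoted by $\emptyset$.

\begin{lemma}\label{descent}
There are functions $g_h:\Z_M\to\C$, for $h\in\Z_M^j$ and $0\leq j\leq s-1$, such that $\|g_h\|_{L^2}\leq1$ and
\begin{gather}
\gamma^2|\widehat{g_h}|^2\leq w_h,\label{clean}\\
|\widehat{g_\emptyset}|\leq|\widehat g|,\qquad|\widehat{g_{(h,t)}}|\leq|\widehat{\Delta_tg_h}|,\label{dominate}\\
\E_{h\in\Z_M^j}\|g_h\|_h\geq\eps_j.\label{large}
\end{gather}
\end{lemma}

\begin{proof}
Given $f$ with $\|f\|_{L^2}\leq1$, let $\Pi_hf$ be obtained by deleting from the Fourier expansion of $f$ all $\theta$ with $\gamma^2|\widehat f(\theta)|^2>w_h(\theta)$. Then
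\[
\|f-\Pi_hf\|_h\leq\sum_{\theta\text{ deleted}}|\widehat f(\theta)|w_h(\theta)^{1/2}\leq\gamma.
\]
Define $g_\emptyset:=\Pi_\emptyset g$. Given $g_h$, put $m_t:=\max(1,\|\Delta_tg_h\|_{L^2})$ and
\[
g_{(h,t)}:=\Pi_{(h,t)}(\Delta_tg_h/m_t).
\]
Then \eqref{clean} and \eqref{dominate} are clear, and \eqref{contra} gives \eqref{large} for $j=0$.

Since $\E_t\|\Delta_tg_h\|_{L^2}^2=\|g_h\|_{L^2}^4$, we have $\E_tm_t^2\leq2$. By Lemma \ref{derived}(i), Cauchy--Schwarz and the bound $\|\Delta_tg_h/m_t\|_{(h,t)}\leq1$,
\[
\|g_h\|_h^4\leq\big(\E_t\|\Delta_tg_h\|_{(h,t)}\big)^2\leq2\E_t\|\Delta_tg_h/m_t\|_{(h,t)}\leq2\E_t\|g_{(h,t)}\|_{(h,t)}+2\gamma.
\]
Averaging over $h$ gives $\E_{h,t}\|g_{(h,t)}\|_{(h,t)}\geq\eps_j^4/2-\gamma\geq\eps_{j+1}$.
\end{proof}

\noindent\textit{The ascent.} For a set $\Omega$ of frequencies write
\[
\sigma_h(\Omega):=\sum_{\theta\in\Omega}|\widehat{g_h}(\theta)|^2,\qquad w_h(\Omega):=\sum_{\theta\in\Omega}w_h(\theta),
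\]
and put $\Omega(r,R):=\{\theta:\|r\theta\|\leq R/M\}$. Define
\[
\lambda_{s-1}:=\gamma^2/8s,\quad\lambda_{j-1}:=\lambda_j^{85},\qquad R_{s-1}:=Y,\quad R_{j-1}:=Y^{33^s}R_j.
\]
We have $\gamma\geq(\eta/8)^{4^{s-1}}$ and $\eta\leq1/8s$, so that $\lambda_{s-1}\geq\eta^{5^s}$. Consequently
\begin{equation}\label{sizes}
\lambda_j\geq\eta^{425^s}\geq\delta,\qquad Y\leq R_j\leq P^{132^s}\leq P^{K/100}\qquad(0\leq j\leq s-1).
\end{equation}

\begin{lemma}\label{ascent}
For each $0\leq j\leq s-1$ there are an integer $1\leq r_j\leq R_j$ and a $\lambda_j$-thick set $S_j\subseteq\Z_M^j$ such that $\sigma_h(\Omega(r_j,R_j))\geq\lambda_j$ for all $h\in S_j$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{key} assuming Lemma \ref{ascent}]
Take $j=0$. The set $\Omega(r_0,R_0)$ has at most $3R_0$ elements. By \eqref{dominate} and \eqref{sizes}, one of them satisfies $|\widehat g(\theta)|\geq1/R_0$. This $\theta$ is within $R_0/M$ of a fraction with denominator $r_0$, so partial summation gives
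\[
M/R_0\leq\Big|\sum_bg(b)e(-\theta b)\Big|\leq5R_0\|g\|_{\fM(P^K)}\leq5R_0P^{-K}B.
\]
This contradicts \eqref{sizes}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ascent}]
We use downward induction on $j$. For $j=s-1$ each $\Phi_{h,p}$ is a multiple of the indicator of an interval, so $w_h(\theta)\leq(2M\|\theta\|)^{-2}$. By \eqref{clean}, the $\sigma_h$-mass outside $\Omega(1,Y)$ is at most $1/(2\gamma^2Y)\leq\gamma^2/8$. By \eqref{large}, at least $\gamma M^{s-1}/2$ points $h$ have $\|g_h\|_{L^2}\geq\gamma/2$, and for these $\sigma_h(\Omega(1,Y))\geq\gamma^2/8$. There are fewer than $sM^{s-2}$ lines in all, so Lemma \ref{prune} provides a $(\gamma/2s)$-thick set of such $h$. We may therefore take $r_{s-1}:=1$.

Suppose that the assertion holds for some $j\geq1$. Write $\lambda,r,R$ for $\lambda_j,r_j,R_j$, and put $\Omega:=\Omega(r,R)$. Let $S\subseteq\Z_M^{j-1}$ be the $\lambda$-thick set obtained from $S_j$ by forgetting the last coordinate. For $h\in S$, \eqref{dominate} and Parseval's identity in $t$ give
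\[
\lambda^2\leq\E_t\sum_{\theta\in\Omega}|\widehat{\Delta_tg_h}(\theta)|^2=\sum_\xi|\widehat{g_h}(\xi)|^2\sigma_h(\xi+\Omega).
\]
So there is a frequency $\xi(h)$ with
\begin{equation}\label{heavy}
\sigma_h(\xi(h)+\Omega)\geq\lambda^2,\qquad w_h(\xi(h)+\Omega)\geq\gamma^2\lambda^2\geq4\lambda^3,
\end{equation}
where the second bound comes from \eqref{clean}.

\medskip
\noindent\textit{Step 1: the frequencies are nearly rational.} Let $h\in S$, write $\xi=\xi(h)$, and put $\ell:=\lfloor\lambda^3M/100R\rfloor$. For $\theta\in\Omega$ we have $|\E_{m\in[\ell]}e(r\theta m)|\geq0.9$. Thus \eqref{heavy} and Parseval's identity yield
\[
\E_{b\in\Z_M}\E_p\big|\E_{m\in[\ell]}e(-r\xi m)\Phi_{h,p}(b+rm)\big|^2\geq3\lambda^3.
\]
There are at most $2r\ell\leq\lambda^3M$ values of $b$ for which $b+r[\ell]$ meets both $I_h$ and its complement in $\Z_M$. Hence there is an integer $b$ with $b+r[\ell]\subseteq I_h$ and
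\[
\E_p\big|\E_{m\in[\ell]}e(-r\xi m)\phi_{ph}(pb+rpm)\big|\geq\lambda^3\geq\delta.
\]
By Lemma \ref{derived}(iii), the function $\Theta(a,x):=\phi_{ah}(ab+rx)$ lies in $\cC_s(\Z^2)$. Proposition \ref{rational} now gives $\alpha(h)\in\Q/\Z$, of order at most $Y$, such that
\begin{equation}\label{near}
\|r\xi(h)-\alpha(h)\|\leq Y/\ell\leq Y^2R/M.
\end{equation}

\noindent\textit{Step 2: additive quadruples.} Suppose that $j\geq2$. We verify \eqref{energy}. Let $T\subseteq S$ lie on a line, and label its points by the varying coordinate $t$. The function
\[
\kappa(x):=\max(0,1-M\|x\|/2R)
\]
on $\R/\Z$ has non-negative Fourier coefficients with sum $1$. Therefore the function $c_{t,p}$ defined by
\[
\widehat{c_{t,p}}(\theta):=\kappa\big(r(\theta-\xi(t))\big)\widehat{\Phi_{t,p}}(\theta)
\]
is $1$-bounded. Its spectrum lies in $\xi(t)+\Omega(r,2R)$, and by \eqref{heavy} we have $\E_p\langle\Phi_{t,p},c_{t,p}\rangle\geq\lambda^3$. Fix $p$ for which $\sum_{t\in T}\langle\Phi_{t,p},c_{t,p}\rangle\geq\lambda^3|T|$, and write $c_t:=c_{t,p}$.

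Let $A$ be the $M\times M$ matrix with entries $A(b,b+t):=\one_T(t)\overline{c_t(b)}$. By Lemma \ref{derived}(ii),
\[
\lambda^3|T|\leq\frac1M\E_y\sum_{b,b'}\overline{u(b,y)}A(b,b')u(b',y)\leq\|A\|_{\mathrm{op}}.
\]
It follows that
\begin{align*}
\lambda^{12}|T|^4&\leq\operatorname{tr}(AA^*AA^*)\\
&=\sum_{\substack{t_1,\dots,t_4\in T\\t_1+t_2=t_3+t_4}}\ \sum_b\overline{c_{t_1}(b)}\,c_{t_3}(b+t_1-t_3)\,\overline{c_{t_2}(b+t_1-t_3)}\,c_{t_4}(b).
\end{align*}
The inner sum has modulus at most $M$, and it vanishes unless
\[
\xi(t_1)+\xi(t_2)-\xi(t_3)-\xi(t_4)\in\Omega(r,8R).
\]
In that case \eqref{near} and \eqref{sizes} show that
\[
\|\alpha(t_1)+\alpha(t_2)-\alpha(t_3)-\alpha(t_4)\|\leq12Y^2R/M<Y^{-4}.
\]
The element on the left has order at most $Y^4$, so it is zero. This proves \eqref{energy}.

\medskip
\noindent\textit{Step 3: a common denominator.} By Proposition \ref{common}, there are a $\lambda_{j-1}$-thick set $S_{j-1}\subseteq S$ and an integer $1\leq U\leq Y^{32^s}$ with $U\alpha=0$ on $S_{j-1}$. (When $j=1$ this is trivial, since $S$ is a point.) Put $r_{j-1}:=Ur\leq R_{j-1}$. If $h\in S_{j-1}$ and $\theta\in\xi(h)+\Omega$, then \eqref{near} gives
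\[
\|r_{j-1}\theta\|\leq U(Y^2+1)R/M\leq R_{j-1}/M.
\]
So $\sigma_h(\Omega(r_{j-1},R_{j-1}))\geq\lambda^2\geq\lambda_{j-1}$ by \eqref{heavy}, and the induction is complete.
\end{proof}

\section{Uniformity of the primes, and the proof of Theorem \ref{gowers}}\label{primes}

Let $N$ be large and $2\leq s\leq\frac1{250}\log\log N$. Then
\begin{equation}\label{range}
4^sK^2=(4\cdot10^8)^s\leq(\log N)^{0.08}.
\end{equation}
We take $P:=\lfloor z^{1/K}\rfloor$. Thus \eqref{params} holds, $Y^2\leq P^K\leq z$, and $\eta\leq z^{-1/(2K^2)}$. We write $\cL$ for a quantity of size $(\log N)^{O(1)}$, which may change from line to line, and we use freely the bound $\sum_{n\leq x}\tau(n)^6\leq x\cL$ for $x\leq N$. Throughout the section $\phi$ is tame.

We begin by converting Proposition \ref{key} into estimates for sums of Type II and Type I.

\begin{lemma}[Type II sums]\label{typeII}
Let $A,B\geq z$ be integers. Let $g$ be $1$-bounded and supported on $[B]$, with $\|g\|_{\fM(z)}\leq B/z$. Then
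\[
\sum_{a\in[A]}\Big|\sum_bg(b)\phi(ab)\Big|^2\leq3\eta AB^2.
\]
\end{lemma}

\begin{proof}
Expanding the square shows that $\psi(a):=|\E_{b\in[B]}g(b)\phi(ab)|^2$ lies in $\cC_s(\Z)$. By Proposition \ref{sample},
\[
\sum_{a\in[A]}\psi(a)\leq\E_p\,p\sum_{a\in[A/p]}\psi(pa)+\delta A\leq2P\sum_{a\in[A/P]}\E_p\psi(pa)+\delta A.
\]
Proposition \ref{key}, applied to $x\mapsto\phi(ax)$, gives $\E_p\psi(pa)\leq\E_p\psi(pa)^{1/2}\leq\eta$.
\end{proof}

\begin{lemma}[Type I sums]\label{typeI}
For each $a\in[N^{3/4}]$ let $f_a:\R\to\R$ be supported in $[1,N/a]$, with total variation at most $\tau(a)^2$. Put $F(n):=\sum_{ab=n,\,a\leq N^{3/4}}f_a(b)$, and suppose that $\|F\|_{\fM(z)}\leq N/z^2$. Then $|\sum_nF(n)\phi(n)|\leq\eta^{1/2}\cL N$.
\end{lemma}

\begin{proof}
Put $B:=\lfloor N/P\rfloor$ and $F_p(m):=\sum_{ab=m,\,a\leq N^{3/4}}f_a(pb)$. Then $F_p$ is supported on $[B]$ and $|F_p|\leq\tau^3$. By Proposition \ref{sample} and partial summation,
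\[
\E_p\Big|\sum_b(p\one_{p\mid b}-1)f_a(b)\phi(ab)\Big|\leq\delta\tau(a)^2N/a.
\]
Summing over $a$, we get
\begin{equation}\label{insert}
\Big|\sum_nF(n)\phi(n)\Big|\leq2P\,\E_p\Big|\sum_mF_p(m)\phi(pm)\Big|+\delta\cL N.
\end{equation}

Next we check that $F_p$ is small on the major arcs. For a real interval $I$ and $r\leq z$, both of the sums
\[
\sum_{b:\,ab\in I}f_a(pb)e(cab/r)\qquad\text{and}\qquad\frac1p\sum_{b:\,ab\in pI}f_a(b)e(cab/r)
\]
are equal to $\one_{r\mid ca}\int_{I/a}f_a(pt)\,dt+O(r\tau(a)^2)$. Hence
\[
\|F_p\|_{\fM(z)}\leq\|F\|_{\fM(z)}/p+zN^{3/4}\cL\leq B/z.
\]
Proposition \ref{key} therefore applies to $F_{p'}/\cL$ for each fixed $p'\in\cP$, and gives
\begin{equation}\label{fixed}
\E_p\Big|\sum_mF_{p'}(m)\phi(pm)\Big|\leq\eta\cL B.
\end{equation}

Finally, suppose that $|p-p'|\leq\eta^{1/2}P$. A given point of $[1,N/a]$ lies between $pb$ and $p'b$ for at most $1+\eta^{1/2}N/(aP)$ integers $b$. Thus
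\[
\sum_m|F_p(m)-F_{p'}(m)|\leq\sum_{a\leq N^{3/4}}\tau(a)^2\Big(1+\frac{\eta^{1/2}N}{aP}\Big)\leq\eta^{1/2}\cL B.
\]
Split $\cP$ into $O(\eta^{-1/2})$ classes of diameter at most $\eta^{1/2}P$, and use \eqref{fixed} for one $p'$ from each class. This bounds the average in \eqref{insert} by $\eta^{1/2}\cL B$, as required.
\end{proof}

We need two pieces of arithmetic information. The first is a form of Brun's pure sieve, whose proof is recalled in the Appendix.

\begin{lemma}[Sieve estimates]\label{sieve}
The following hold for large $N$.
\begin{enumerate}
\item[(i)] Let $m\in\{1,2\}$ and $x\geq N^{1/4}$, and let $\mathcal K\subseteq[0,x]^m$ be convex. For each prime $p\leq z$ let $\mathcal A_p\subseteq\Z_p^m$ have density $\varpi_p\leq(\log\log N)/p$. Then the number of $n\in\mathcal K\cap\Z^m$ whose reduction modulo $p$ lies outside $\mathcal A_p$ for all $p\leq z$ is
\[
\operatorname{vol}(\mathcal K)\prod_{p\leq z}(1-\varpi_p)+O(x^mz^{-20}).
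\]
\item[(ii)] There is a function $\Lambda^\flat(n)=\sum_{d\mid n}c_d$, where $|c_d|\leq\log N$ and $c_d=0$ for $d>N^{1/12}$, such that $\sum_{n\leq x}|\Lambda^\sharp(n)-\Lambda^\flat(n)|\leq xz^{-19}$ for all $x\geq1$.
\end{enumerate}
\end{lemma}

The second is due to OpenAI \cite{oai-siegel}. Detailed proofs have also been given by Banks \cite{banks} and Guo \cite{guo}.

\begin{theorem}[No exceptional zeros]\label{siegel}
There is an absolute constant $c_0>0$ such that, for every primitive real character $\chi$ of conductor $q\geq3$, every real zero $\beta\in(0,1)$ of $L(\cdot,\chi)$ satisfies $(1-\beta)\log q\geq c_0$.
\end{theorem}

Write $E:=(\Lambda-\Lambda^\sharp)\one_{[N]}$. On $[N]$ both $\Lambda$ and $\Lambda^\sharp$ take values in $[0,\log N]$, so $|E|\leq\log N$.

\begin{lemma}[Major arcs]\label{major}
For $N^{1/3}\leq x\leq N$ we have $\|E\one_{[x]}\|_{\fM(z)}\leq xz^{-10}$.
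\end{lemma}

\begin{proof}
It suffices to show that the sum of $E(n)$ over $n\leq y$ with $n\equiv b\pmod r$ is $O(xz^{-19})$ whenever $1\leq b\leq r\leq z$ and $y\leq x$. This is trivial if $y<N^{1/4}$. If $(b,r)>1$, then $\Lambda^\sharp$ contributes nothing and $\Lambda$ contributes $O(\log^2N)$.

In the remaining case, the prime number theorem for progressions \cite[Corollary 11.17]{mv} and Theorem \ref{siegel} show that $\Lambda$ contributes
\[
y/\varphi(r)+O\big(ye^{-c_1\sqrt{\log y}}+y^{1-c_0/\log z}\big)=y/\varphi(r)+O(xz^{-19}),
\]
where $c_1>0$ is absolute. Writing $n=b+rn'$ and applying Lemma \ref{sieve}(i) to $n'$, we see that $\Lambda^\sharp$ also contributes $y/\varphi(r)+O(xz^{-19})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gowers}]
Let $V:=N^{1/3}$. We use subscripts for truncations, so that for example $\mu_{>V}(n):=\mu(n)\one_{n>V}$. Put $\upsilon:=\mu_{>V}*1$. This function is supported on $(V,\infty)$ and bounded by $\tau$. Vaughan's identity reads
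\[
\Lambda=\Lambda_{\leq V}+\mu_{\leq V}*\log-\mu_{\leq V}*\Lambda_{\leq V}*1+\upsilon*\Lambda_{>V}.
\]
Thus $E=F_{\mathrm I}+F_{\mathrm{II}}+F_0$, where these are the restrictions to $[N]$ of
\begin{align*}
F_{\mathrm I}&:=\mu_{\leq V}*\log-\mu_{\leq V}*\Lambda_{\leq V}*1+\upsilon*\Lambda^\flat_{>V}-\Lambda^\flat,\\
F_{\mathrm{II}}&:=\upsilon*E_{>V},\\
F_0&:=\Lambda_{\leq V}+\upsilon*(\Lambda^\sharp-\Lambda^\flat)_{>V}-(\Lambda^\sharp-\Lambda^\flat).
\end{align*}
By Lemma \ref{sieve}(ii) we have $\sum_n|F_0(n)|\leq Nz^{-18}$.

Lemma \ref{major} gives $\|F_{\mathrm{II}}\|_{\fM(z)}\leq\sum_{a\leq N/V}\tau(a)z^{-10}N/a$. Using it again for $E$ itself, we deduce that $\|F_{\mathrm I}\|_{\fM(z)}\leq N/z^2$. On expanding $\Lambda^\flat$, one sees that $F_{\mathrm I}/(10\log N)$ has the shape required in Lemma \ref{typeI}; in the third term the variable $a$ is at most $(N/V)N^{1/12}=N^{3/4}$. Hence
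\[
\Big|\sum_nF_{\mathrm I}(n)\phi(n)\Big|\leq\eta^{1/2}\cL N.
\]

It remains to treat the sum of $\upsilon(a)E(b)\phi(ab)$ over $a,b>V$ with $ab\leq N$. Cover $(V,N/V]$ by $O(\eta^{-1/4}\log N)$ disjoint intervals $(A/(1+\eta^{1/4}),A]$ with $V<A\leq N/V$. For $a$ in such an interval, replace the condition $b\leq N/a$ by $b\leq N/A$. At most $\eta^{1/4}N/a+1$ values of $b$ are lost, so the total error is at most $\eta^{1/4}\cL N$. By Lemma \ref{major}, we may apply Lemma \ref{typeII} to $g:=E\one_{(V,N/A]}/\log N$. Together with Cauchy--Schwarz in $a$, this bounds the contribution of each interval by $\eta^{1/2}\cL N$.

Altogether $|\sum_nE(n)\phi(n)|\leq\eta^{1/4}\cL N\leq\eta^{1/5}N$ for every tame $\phi$. By Proposition \ref{stash} and \eqref{range},
\[
\|E/\log N\|_{U^s}\leq\exp\Big(-\frac{(\log N)^{1/3}}{10\cdot4^sK^2}\Big)\leq\exp\big(-\tfrac1{10}(\log N)^{0.253}\big).
\]
This implies the theorem when $N$ is large.
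\end{proof}

\section{Counting progressions, and the proof of Theorem \ref{count}}\label{counting}

In this section $(n,d)$ ranges over pairs of positive integers with $n+(k-1)d\leq N$. Because $N'>2N$, a progression in $\Z_{N'}$ whose terms and common difference all lie in $[N]$ is a genuine progression. Apply \eqref{gvn} with $s=k$ to the forms $d,n,n+d,\dots,n+(k-1)d$. For $1$-bounded functions $w,f_0,\dots,f_{k-1}$ on $[N]$ we obtain
\[
\Big|\sum_{n,d}w(d)\prod_{i=0}^{k-1}f_i(n+id)\Big|\leq16N^2\min_i\|f_i\|_{U^k}.
\]
We use this and Theorem \ref{gowers} to replace $\Lambda$ by $\Lambda^\sharp$ one factor at a time, taking $w$ or $f_0$ to be a suitable sign. Since $k(\log N)^k=\exp(O((\log\log N)^2))$, the result is
\begin{align}
\sum_d\Big|\sum_n\Big(\prod_{i=0}^{k-1}\Lambda(n+id)-\prod_{i=0}^{k-1}\Lambda^\sharp(n+id)\Big)\Big|&\leq N^2e^{-\frac12(\log N)^{1/4}},\label{by-d}\\
\sum_n\Big|\sum_d\Big(\prod_{i=1}^{k-1}\Lambda(n+id)-\prod_{i=1}^{k-1}\Lambda^\sharp(n+id)\Big)\Big|&\leq N^2e^{-\frac12(\log N)^{1/4}}.\label{by-n}
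\end{align}
Pairs for which some $n+id$ is a proper prime power contribute $O(kN^{3/2}\log^kN)$. So both estimates remain true, with an extra factor $2$, when $\Lambda$ is restricted to the primes.

The sums involving $\Lambda^\sharp$ are evaluated by Lemma \ref{sieve}(i). Here $(W/\varphi(W))^k\leq z$. We also note that if $l\leq k$, and $\varpi_p\leq\min(l,p-1)/p$ for all $p$, then
\begin{equation}\label{series}
\prod_{p\leq z}(1-\varpi_p)(1-1/p)^{-l}\geq e^{-O(k)}.
\end{equation}
Indeed the factor at $p$ is at least $1/p$ for $p\leq2k$, and is at least $\exp(-O(k^2/p^2))$ for $p>2k$.

For (i), we sieve the triangle of pairs $(n,d)$, which has area $N^2/(2(k-1))+O(N)$. The number of pairs modulo $p$ for which no $n+id$ vanishes is $p-1$ if $p\leq k$, and $(p-1)(p-k+1)$ otherwise. Therefore
\[
\sum_{n,d}\prod_{i=0}^{k-1}\Lambda^\sharp(n+id)=\frac{N^2}{2(k-1)}\prod_{p\leq z}\beta_p+O(N^2z^{-19}).
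\]
We have $\prod_{p>z}\beta_p=1+O(k^2/z)$, and $\fS_k\geq e^{-O(k)}$ by the argument used for \eqref{series}. Now (i) follows from \eqref{by-d}.

For (ii), fix a prime $n\in(z,N/2]$ and sieve the variable $d$, which runs over an interval of length $\gg N/k$. Exactly $\min(k-1,p-1)$ classes are removed modulo $p$. By \eqref{series} with $l=k-1$,
\[
\sum_d\prod_{i=1}^{k-1}\Lambda^\sharp(n+id)\geq e^{-O(k)}N.
\]
It follows from \eqref{by-n} that at most $e^{O(k)}Ne^{-\frac12(\log N)^{1/4}}$ such $n$ fail to begin a progression of primes. Adding the primes up to $z$, we obtain (ii).

For (iii), fix an admissible $d\leq N/2k$ and sieve the variable $n$. One class is removed modulo $p$ if $p\mid d$. Otherwise $p>k$, and $k$ classes are removed. We conclude as before, using \eqref{series} with $l=k$ and \eqref{by-d}. This completes the proof of Theorem \ref{count}, and with it that of Theorem \ref{main}.\qed

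\section{Further remarks}\label{remarks}

The range of $s$ in Theorem \ref{gowers} cannot be enlarged by more than a constant factor. Keeping only the term $t=0$ in the recursion for the Gowers norms, we have
\[
\|E\|_{U^s}^{2^s}=\E_t\|\Delta_tE\|_{U^{s-1}}^{2^{s-1}}\geq\frac1{N'}\|E^2\|_{U^{s-1}}^{2^{s-1}}\geq\frac1{N'}\|E\|_{L^2}^{2^s}.
\]
The primes alone show that $\|E\|_{L^2}\gg(\log N)^{1/2}$. Thus $\|E\|_{U^s}\gg(\log N)^{1/2}$ as soon as $2^s\geq\log N$.

We have made no effort to optimise the constant $\frac1{250}$. By the preceding remark, however, a proof that the primes up to $N$ contain progressions of length $C\log\log N$ for every $C$ could not rest on the smallness of $\|E\|_{U^{k-1}}$. We do not know how to obtain such a result, still less the conjectured length $2\log N/\log\log N$.

Finally, our argument uses the multiplicative structure of the full set of primes. It gives no new information about arbitrary subsets of the primes of positive relative density, which are the subject of \cite[Theorem 1.2]{gt}.

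\appendix
\section{Proof of Lemma \ref{sieve}}

Put $J:=\lceil\log z\rceil$, and write $\nu(d)$ for the number of prime factors of $d$. For $d\mid W$, let $\chi_d(n)$ indicate that $n$ reduces into $\mathcal A_p$ for every $p\mid d$. By the Bonferroni inequalities,
\begin{equation}\label{bonf}
\Big|\prod_{p\leq z}(1-\chi_p(n))-\sum_{\substack{d\mid W\\\nu(d)<J}}\mu(d)\chi_d(n)\Big|\leq\sum_{\substack{d\mid W\\\nu(d)=J}}\chi_d(n).
\end{equation}
Every $d$ occurring here is at most $z^J=\exp(O((\log N)^{2/3}))$. The mean of the right-hand side over $\Z_W^m$ is at most
\begin{equation}\label{tail}
\frac1{J!}\Big(\sum_{p\leq z}\varpi_p\Big)^J\leq\Big(\frac{e(\log\log N)^2}J\Big)^J\leq z^{-20}.
\end{equation}

A residue class modulo $d$ contains $\operatorname{vol}(\mathcal K)d^{-m}+O(x^{m-1})$ points of $\mathcal K$. So the sum of $\chi_d$ over $\mathcal K\cap\Z^m$ is $\operatorname{vol}(\mathcal K)$ times its mean, with error $O(d^mx^{m-1})$. These errors total $O(z^{3J}x^{m-1})=O(x^mz^{-20})$. Part (i) follows on summing \eqref{bonf} over $\mathcal K\cap\Z^m$ and comparing with its average over $\Z_W^m$.

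For (ii), take $m=1$ and $\mathcal A_p=\{0\}$. Put $c_d:=\mu(d)W/\varphi(W)$ if $d\mid W$ and $\nu(d)<J$, and $c_d:=0$ otherwise. Since $\sum_{n\leq x}\chi_d(n)\leq x/d$ and $W/\varphi(W)\leq\log N$, the claim follows from \eqref{bonf} and \eqref{tail}.\qed

\end{document}
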